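\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{exmp}[theorem]{Example}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\newtheorem*{remarks}{Remarks}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\scriptM}{\mathcal{M}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\codim}{codim}

\begin{document}

\title[Brascamp--Lieb inequalities in step-two groups]{Brascamp--Lieb inequalities in the Heisenberg group and other step-two groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We find all exponents, endpoints included, for which the Brascamp--Lieb form associated with homogeneous subgroups of a graded step-two group is bounded, with or without a cutoff. In the Heisenberg group this extends Huang's Finner-like inequalities to arbitrary isotropic kernels, and shows that the necessary conditions of Huang and Stovall are sufficient.
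\end{abstract}

\maketitle

\section{Introduction}\label{S:intro}
For linear surjections $\pi_j$ on a Euclidean space $\Sigma$, Bennett, Carbery, Christ and Tao \cite{BCCT1,BCCT2} found all exponents for which the form
\[
\scriptM_\Sigma(f_1,\dots,f_M):=\int_\Sigma\prod_{j=1}^Mf_j(\pi_j(x))\,dx
\]
satisfies
\begin{equation}\label{E:strong}
|\scriptM_\Sigma(f_1,\dots,f_M)|\le C\prod_{j=1}^M\|f_j\|_{p_j}
\end{equation}
for all continuous, compactly supported $f_j$. We call $\scriptM_\Sigma$ \emph{bounded} in this case, and we take $p_j\in(0,\infty]$ throughout. The case of coordinate projections is due to Finner \cite{Finner}, and Huang \cite{Huang} recently proved its counterpart for vertical projections in the Heisenberg group. In this paper we prove the counterpart of the full theorem of \cite{BCCT1,BCCT2}, in the Heisenberg group and in every other graded group of step two.

Write $\HH^n=\R^{2n}\times\R$, with the product
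\[
(w,t)\bullet(w',t')=(w+w',t+t'+\tfrac12\omega(w,w')),\qquad\omega((x,y),(x',y'))=x\cdot y'-y\cdot x'.
\]
Let $K_1,\dots,K_M\le\R^{2n}$ be isotropic subspaces, which means exactly that each $K_j\times\{0\}$ is a subgroup. Let $L_j$ be the orthogonal projection onto $V_j=K_j^\perp$. The \emph{vertical projection} along the left cosets of $K_j\times\{0\}$ is
\begin{equation}\label{E:vertical}
\pi_j(w,t):=(L_jw,\,t-\tfrac12\omega(L_jw,w)).
\end{equation}

\begin{theorem}\label{T:heis}
For the maps \eqref{E:vertical}, $\scriptM_{\HH^n}$ is bounded if and only if
\begin{gather}
\tag{$A$}\label{A}2n+2=\sum_{j=1}^M\frac{\dim V_j+2}{p_j},\\
\tag{$B$}\label{B}\dim U+\dim U'+2\le\sum_{j=1}^M\frac{\dim L_jU+\dim L_jU'+2}{p_j}
\end{gather}
for all subspaces $U,U'\le\R^{2n}$ with $\omega(U,U')=0$.
\end{theorem}

In \cite{Huang,HS}, each kernel lies in the $x$-variables or in the $y$-variables. The criterion then takes the following form.

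\begin{corollary}\label{C:split}
Let $\ell_1,\dots,\ell_M$ be orthogonal projections on $\R^n$. Suppose that $L_j(x,y)=(\ell_jx,y)$ for $j\le m$ and $L_j(x,y)=(x,\ell_jy)$ for $j>m$. Then $\scriptM_{\HH^n}$ is bounded if and only if
\begin{equation}\tag{$B'$}\label{B'}
\dim V+\dim V'+1\le\sum_{j\le m}\frac{\dim\ell_jV+\dim V'+1}{p_j}+\sum_{j>m}\frac{\dim V+\dim\ell_jV'+1}{p_j}
\end{equation}
for all orthogonal subspaces $V,V'\le\R^n$, with equality for $(V,V')=(\R^n,0)$ and $(0,\R^n)$.
\end{corollary}

For coordinate projections $\ell_j$, this is the main theorem of \cite{Huang}. For general $\ell_j$, the conditions are a rewriting of those that Huang and Stovall \cite{HS} proved to be necessary.

We turn to the general setting. Let $G=W\oplus Z$ be a finite-dimensional real Lie algebra with $[W,W]\subset Z$ and $[G,Z]=0$. We make $G$ a group by setting $x\bullet x'=x+x'+\frac12[x,x']$, and we fix an inner product with $W\perp Z$. A \emph{homogeneous subgroup} is a subspace $H=K\oplus Y$ with $K\le W$, $Y\le Z$ and $[K,K]\subset Y$. Each coset $x\bullet H$ meets $H^\perp$ in exactly one point, namely
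\begin{equation}\label{E:pi}
\pi_H(x):=\Big(w_{K^\perp},\big(z-\tfrac12[w_{K^\perp},w_K]\big)_{Y^\perp}\Big),\qquad x=(w,z),
\end{equation}
where subscripts denote orthogonal components. We fix homogeneous subgroups $H_j=K_j\oplus Y_j$ and put $\pi_j=\pi_{H_j}$.

\begin{definition}\label{D:weight}
A \emph{weight} on a vector space $V$ is a function $\nu:V\to\R\cup\{-\infty\}$ for which there is an \emph{adapted} basis $(e_i)$, meaning that $\nu(e_i)\in\R$ and
\[
\nu\Big(\sum x_ie_i\Big)=\max\{\nu(e_i):x_i\ne0\},\qquad\nu(0)=-\infty.
\]
Its \emph{degree} is $\deg\nu=\deg_\nu V:=\sum_i\nu(e_i)$. It is \emph{nonnegative} if every $\nu(e_i)\ge0$. A \emph{Lie weight} on $G$ is a pair of nonnegative weights on $W$ and $Z$, both written $\nu$, such that
\begin{equation}\label{E:Lie}
\nu([u,v])\le\nu(u)+\nu(v),\qquad u,v\in W.
\end{equation}
The \emph{standard} Lie weight $\nu_0$ equals $1$ on $W\setminus\{0\}$ and $2$ on $Z\setminus\{0\}$.
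\end{definition}

Weights restrict to subspaces. We put $\deg_\nu H=\deg_\nu K+\deg_\nu Y$, including for $H=G$, and $\deg_\nu(G/H)=\deg_\nu G-\deg_\nu H$. The main result of the paper is the next theorem.

\begin{theorem}\label{T:main}
Let $\Omega\subset G$ be a bounded open neighborhood of the origin.
\begin{enumerate}
\item $\scriptM_\Omega$ is bounded if and only if every Lie weight $\nu$ satisfies
\begin{equation}\tag{$C$}\label{C}
\sum_{j=1}^M\frac{\deg_\nu(G/H_j)}{p_j}\le\deg_\nu G.
\end{equation}
\item $\scriptM_G$ is bounded if and only if, in addition, \eqref{C} is an equality for $\nu=\nu_0$.
\end{enumerate}
\end{theorem}

Two subgroups already give the type set of every quadratic surface.

\begin{corollary}\label{C:quadratic}
Let $b:\R^d\times\R^d\to\R^m$ be symmetric and bilinear, let $1\le p\le q\le\infty$, and set
\[
Tf(x,z)=\int_{|h|\le1}f(x+h,z+b(h,h))\,dh.
\]
Then $\|Tf\|_q\le C\|f\|_p$ for all continuous, compactly supported $f$ if and only if
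\[
\Big(\frac1p-\frac1q\Big)\deg\nu_3\le\frac1q\deg\nu_1+\Big(1-\frac1p\Big)\deg\nu_2
\]
for all nonnegative weights $\nu_1,\nu_2$ on $\R^d$ and $\nu_3$ on $\R^m$ such that $\nu_3(b(u,v))\le\nu_1(u)+\nu_2(v)$ for all $u,v$.
\end{corollary}

\begin{remarks}\hfill
\begin{enumerate}
\item Once adapted bases and an ordering of the values of $\nu$ are fixed, the degrees in \eqref{C} are integer linear forms in those values. Only finitely many such forms, and finitely many systems \eqref{E:Lie}, can occur. So the admissible $(1/p_j)$ are described by finitely many rational linear inequalities.
\item Necessity is proved with characteristic functions, so the restricted weak-type and strong-type ranges coincide.
\item One would like a criterion of this kind for all connected subgroups of all simply connected nilpotent Lie groups. We do not prove one. Section \ref{S:deform} depends on the step being two, and Section \ref{S:bodies} on the subgroups being homogeneous. We also do not find the best constant in \eqref{E:strong}.
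\end{enumerate}
\end{remarks}

\section{Prior results and innovation}
\subsection{A historical overview}
The linear theory is contained in \cite{Lieb,BCCT1,BCCT2}, and Theorem \ref{T:main} reduces to its finiteness criterion when $Z=0$. The linear inequalities survive small nonlinear perturbations \cite{BBBCF} and have weighted algebraic versions \cite{Duncan}. These results do not detect the gain that comes from curvature.

That gain is understood when all fibers are curves. After work of Christ \cite{Christ}, Tao and Wright \cite{TW} and Stovall \cite{Stovall} showed that, away from endpoints, the bounds are decided by testing on Carnot--Carath\'eodory balls. Endpoints for polynomial curves are treated in \cite{CDSS}.

For fibers of higher dimension, the closest work is that of Gressman. He brought the polynomial method to Radon-like operators \cite{G1}, and used Guth's visibility theorem \cite{Guth} to obtain a testing criterion on a scaling line \cite{G2}. He also characterized, by a semistability condition, the operators with the best possible $L^p$-improving behavior \cite{G3}. Rose \cite{Rose} used the testing criterion to obtain subspace conditions for products of hypersurface averages. Corollary \ref{C:quadratic} complements \cite{G3}: for quadratic surfaces it gives every exponent and assumes no nondegeneracy.

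On groups, Loomis--Whitney inequalities have been proved for $\HH^n$ \cite{FP}, for corank-one Carnot groups \cite{YZhang} and for Reiter--Heisenberg groups \cite{MZ}. All three concern one-dimensional fibers. If the $\pi_j$ are required to be homomorphisms, only H\"older's inequality remains on $\HH^n$ \cite{CLL}. Huang and Stovall \cite{HS} studied the setting of Corollary \ref{C:split}. They gave necessary conditions and different sufficient conditions, and asked for the sharp ones. They also proposed more general linear maps, more general nilpotent groups, and cutoffs. Huang \cite{Huang} settled the coordinate case by inflation maps and a study of quasiextremals. Our results answer the question of \cite{HS} and treat the three proposed extensions in step two.

\subsection{Innovation of the paper}
We use no induction on critical subspaces, no inflation map and no restricted weak-type estimate. Visibility attaches to a probability density $f$ a field of convex bodies of volume at most $1/f$, and B\'ezout's theorem shows that such bodies cannot be too small along an algebraic variety. This pairing is Guth's \cite{Guth}. It was developed in \cite{CV,RZhang,ZK,G2}.

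We add two ingredients. First, we apply B\'ezout's theorem to the rotation of the horizontal space $W$ along a fiber of $\pi_j$. This produces a pointwise constraint involving the Lie bracket. Second, we show that under this constraint the worst case is a Lie weight. To do so we deform a weight in a direction selected by a convex program, in the spirit of Kempf's optimal destabilizing flag \cite{Kempf}. One use of H\"older's inequality then gives the strong-type bound.

\subsection*{Outline}
Section \ref{S:overview} states the pointwise inequality on which the proof rests and gives examples. Section \ref{S:nec} proves the necessary conditions and reduces Theorem \ref{T:main} to the sufficiency in part (1). Section \ref{S:reduce} deduces the other results from that theorem. The pointwise inequality is proved for weights in Section \ref{S:deform} and for convex bodies in Section \ref{S:bodies}. Section \ref{S:vis} proves the two lemmas of the polynomial method that we need, and Section \ref{S:strong} finishes the proof.

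\subsection*{Notations}
We write $c_j=1/p_j$ and $s=\sum_jc_j$. Subspaces and quotients of $G$ carry the induced Lebesgue measure $|\cdot|$, and a zero-dimensional space has measure $1$. The symbol $G/H_j$ denotes the quotient vector space $(W/K_j)\oplus(Z/Y_j)$, and $\bar v$ is the class of $v$ in it. Constants in $\lesssim$ and $\sim$ may depend on $G$, $\Omega$, the $H_j$ and the $p_j$, but never on the $f_j$.

\section{Proof overview}\label{S:overview}
We write $\|\cdot\|_B$ for the norm whose unit ball is the symmetric convex body $B$, and $\dist_B$ for the corresponding distance.

\begin{definition}\label{D:compatible}
Symmetric convex bodies $B\subset G$, $A_j\subset H_j$ and $Q_j\subset G/H_j$ are \emph{compatible} if, for each $j$, we have $A_j\subset B$, the image of $B$ in $G/H_j$ lies in $Q_j$, and
\begin{equation}\label{E:gauss}
\dist_{Q_j}\big(\overline{[u,v]},\,W/K_j\big)\le\|u\|_{A_j}\|\bar v\|_{Q_j},\qquad u\in H_j,\ v\in W.
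\end{equation}
\end{definition}

\begin{proposition}\label{P:bodies}
Assume \eqref{C} for every Lie weight. If $B,A_j,Q_j$ are compatible and $B$ lies in the Euclidean ball of radius $R$ about the origin, then
\begin{equation}\label{E:bodies}
\prod_{j=1}^M\Big(\frac{|A_j|}{|Q_j|}\Big)^{c_j}\le C_R\,|B|^{s-2}.
\end{equation}
\end{proposition}

In Section \ref{S:strong} we construct compatible bodies at each point of $G$. The body $B$ measures the integrand of $\scriptM_\Omega$, the body $Q_j$ measures $f_j$, and $|A_j|^{-1}$ has bounded integral over each fiber of $\pi_j$.

\subsection{Examples}
Let $X_1,\dots,X_n,X_1',\dots,X_n'$ be the standard basis of $\R^{2n}$, so that $\omega(X_i,X_i')=1$.

\begin{exmp}
In $\HH^3$, take the four Lagrangian kernels
\[
\langle X_1,X_2,X_3\rangle,\quad\langle X_1,X_2',X_3'\rangle,\quad\langle X_1',X_2,X_3'\rangle,\quad\langle X_1',X_2',X_3\rangle.
\]
No symplectic change of variables puts them in the form of Corollary \ref{C:split}. Each basis vector lies in exactly two of them, so writing $U$ in echelon form gives $\sum_j\dim L_jU\ge2\dim U$. Also $\dim U+\dim U'\le6$ when $\omega(U,U')=0$. Hence \eqref{A} and \eqref{B} hold with all $p_j=\frac52$.
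\end{exmp}

\begin{exmp}\label{Ex:H1}
In $\HH^1$, take $K_1=\langle X_1\rangle$, $K_2=\langle X_1'\rangle$ and $p_1=p_2=\frac32$. This is the classical endpoint estimate for the planar Radon transform.
\end{exmp}

\subsection{Proof sketch for Example \ref{Ex:H1}}
We check \eqref{E:bodies} when $B$ is a coordinate box with sides $a,b,\rho$. If $A_1$ has length $\alpha\le a$, compatibility forces $|Q_1|\gtrsim b\max\{\rho,\alpha b\}$. Hence $|A_1|/|Q_1|\lesssim\min\{a/(b\rho),b^{-2}\}$, and symmetrically for $j=2$. Multiplying,
\[
\frac{|A_1||A_2|}{|Q_1||Q_2|}\lesssim\min\{\rho^{-2},(ab)^{-2}\}\le|B|^{-1},
\]
which is \eqref{E:bodies}. The bound $\rho^{-2}$ uses only the inclusions, and suffices when $ab\le\rho$, that is, when $B$ is essentially closed under brackets. For all other boxes the loss is recovered from \eqref{E:gauss}.

\section{Weights and the necessary conditions}\label{S:nec}
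We use the following standard facts about flags.
\begin{enumerate}
\item[(F1)] A weight $\nu$ on $V$ is determined by its flag of sublevel spaces $\{\nu\le t\}$. A basis is adapted exactly when each of these spaces is spanned by part of it. If $\nu$ is nonnegative, then $\deg\nu=\int_0^\infty\codim\{\nu\le t\}\,dt$. In particular, the degree does not depend on the basis and is monotone in $\nu$.
\item[(F2)] Any two weights on $V$ have a common adapted basis.
\item[(F3)] For $K\le V$, the \emph{quotient weight} $v+K\mapsto\min_{k\in K}\nu(v+k)$ has as sublevel spaces the images of those of $\nu$. An adapted basis of $K$, together with lifts of least weight of an adapted basis of $V/K$, is an adapted basis of $V$. So the quotient weight has degree $\deg_\nu V-\deg_\nu K$.
\end{enumerate}

By \eqref{E:pi}, each $x\in G$ is uniquely $\eta\bullet u$ with $\eta=\pi_j(x)\in H_j^\perp$ and $u\in H_j$. This change of variables is triangular, and
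\begin{equation}\label{E:fubini}
dx=d\eta\,du.
\end{equation}
The measure $du$ is also invariant under left translation in $H_j$.

\begin{lemma}\label{L:nec}
If $\scriptM_\Omega$ is bounded, then \eqref{C} holds for every Lie weight.
\end{lemma}

\begin{proof}
Let $(e_i)$ be the union of adapted bases of $W$ and $Z$. For $0<\delta\le1$, put
\[
B_\delta=\Big\{\sum x_ie_i:|x_i|\le\delta^{\nu(e_i)}\Big\}.
\]
After shortening the $e_i$, we have $B_\delta\subset B_1\subset\Omega$. Different adapted bases give comparable boxes, uniformly in $\delta$. So (F3) gives $|B_\delta|\sim\delta^{\deg_\nu G}$ and $|B_\delta\cap H_j|\sim\delta^{\deg_\nu H_j}$, with constants depending on $\nu$.

By \eqref{E:Lie}, $B_\delta\bullet B_\delta\subset CB_\delta$. If $x\in B_\delta$, the fiber of $\pi_j$ through $x$ therefore meets $CB_\delta$ in a set containing $x\bullet(B_\delta\cap H_j)$. By \eqref{E:fubini},
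\[
|\pi_j(B_\delta)|\le\frac{|CB_\delta|}{|B_\delta\cap H_j|}\lesssim\delta^{\deg_\nu(G/H_j)}.
\]
Approximating the characteristic functions of the compact sets $\pi_j(B_\delta)$ from above, \eqref{E:strong} gives $|B_\delta|\lesssim\prod_j|\pi_j(B_\delta)|^{c_j}$. Now let $\delta\to0$.
\end{proof}

\begin{lemma}\label{L:scaling}
$\scriptM_G$ is bounded if and only if $\scriptM_\Omega$ is bounded and \eqref{C} is an equality for $\nu_0$.
\end{lemma}

\begin{proof}
The dilation $D_r(w,z)=(rw,r^2z)$ commutes with each $\pi_j$. It multiplies measure on $G$ by $r^{\deg_{\nu_0}G}$, and on $H_j^\perp$ by $r^{\deg_{\nu_0}(G/H_j)}$. So boundedness of $\scriptM_G$ forces the equality. Conversely, the equality shows that $\scriptM_{D_r\Omega}$ and $\scriptM_\Omega$ have the same best constant, and $D_r\Omega$ contains any given compact set for large $r$.
\end{proof}

Thus only the sufficiency in Theorem \ref{T:main}(1) remains to be proved.

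\section{Reducing the other results to Theorem \ref{T:main}}\label{S:reduce}
\begin{proof}[Proof of Theorem \ref{T:heis}]
Here $W=\R^{2n}$, $Z=\R$ and $Y_j=0$, and \eqref{A} is the equality for $\nu_0$. Assume \eqref{A}, and set
\[
\Delta(U)=2n-\dim U-\sum_jc_j(\dim V_j-\dim L_jU).
\]
Then $\Delta(0)=2(s-1)$, and \eqref{B} reads
\begin{equation}\label{E:Delta}
\Delta(U)+\Delta(U')\ge2(s-1)\qquad\text{whenever }\omega(U,U')=0.
\end{equation}
For a Lie weight $\nu$, let $W_t=\{w\in W:\nu(w)\le t\}$, and let $\tau$ be the value of $\nu$ on $Z\setminus\{0\}$. By (F1) and (F3), condition \eqref{C} reads
\begin{equation}\label{E:Delta int}
\int_0^\infty\Delta(W_t)\,dt\ge(s-1)\tau.
\end{equation}

Suppose that \eqref{E:Delta} holds. Taking $U'=0$ gives $\Delta\ge0$. By \eqref{E:Lie}, $\omega(W_t,W_{t'})=0$ when $t+t'<\tau$, so $\omega(W_t,W_{\tau-t})=0$ for all but finitely many $t$. Hence the left side of \eqref{E:Delta int} is at least
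\[
\frac12\int_0^\tau\big(\Delta(W_t)+\Delta(W_{\tau-t})\big)\,dt\ge(s-1)\tau.
\]

Conversely, suppose that \eqref{E:Delta int} holds for all Lie weights, and let $\omega(U,U')=0$. Give nonzero vectors the weight $0$ in $U\cap U'$, the weight $1$ in the rest of $U+U'$, and the weight $2$ elsewhere, and take $\tau=2$. This is a Lie weight, because $\omega(U\cap U',U+U')=0$. So $\Delta(U\cap U')+\Delta(U+U')\ge2(s-1)$. Since
\[
\dim L_j(U\cap U')+\dim L_j(U+U')\le\dim L_jU+\dim L_jU',
\]
we obtain \eqref{E:Delta}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{C:split}]
Put $\sigma(U)=\sum_jc_j\dim(U\cap K_j)-(s-1)\dim U$. Then \eqref{A} says $\sigma(\R^{2n})=2(s-1)$, \eqref{B} says $\sigma(U)+\sigma(U')\le2(s-1)$, and \eqref{B'} says $\sigma(V\times V')\le s-1$. Moreover $\sigma(V\times V')=\sigma(V\times0)+\sigma(0\times V')$.

If $V\perp V'$, then $V\times V'$ is isotropic, so \eqref{B} implies \eqref{B'}. The two equalities then follow from \eqref{A}.

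Conversely, the two equalities give \eqref{A}, and $V=V'=0$ gives $s\ge1$. For $U\le\R^{2n}$, let $U_x=\{x:(x,0)\in U\}$ and $U_y=\{y:(0,y)\in U\}$. The subspace $U_x\times U_y\le U$ contains every $U\cap K_j$, so $\sigma(U)\le\sigma(U_x\times U_y)$. If $\omega(U,U')=0$, then $U_x\perp U'_y$ and $U'_x\perp U_y$. Therefore
\[
\sigma(U)+\sigma(U')\le\sigma(U_x\times U'_y)+\sigma(U'_x\times U_y)\le2(s-1).\qedhere
\]
\end{proof}

\begin{remark}
Suppose that the $\ell_j$ are coordinate projections. Replace $V$ by the coordinate subspace indexed by the first nonzero positions of its vectors, and $V'$ by the one indexed by the last nonzero positions of its vectors. This does not decrease $\sigma(V\times V')$, and it preserves orthogonality. So \eqref{B'} need only be tested on coordinate subspaces, where $\sigma$ is additive. The criterion becomes the statement that the numbers $\sigma(\langle X_i\rangle)$ and $\sigma(\langle X_i'\rangle)$ agree for each $i$, are nonnegative, and have sum $s-1$ over $i$. This is the criterion of \cite{Huang}.
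\end{remark}

\begin{proof}[Proof of Corollary \ref{C:quadratic}]
Take $W=\R^d\times\R^d$, $Z=\R^m$ and
\[
[(x,y),(x',y')]=2b(x',y)-2b(x,y').
\]
Let $H_1=\R^d\times0$ and $H_2=0\times\R^d$. Then $\pi_1=(y,z-b(x,y))$ and $\pi_2=(x,z+b(x,y))$. Put $f_1(y,\zeta)=f(y,\zeta+b(y,y))$ and $f_2(x,\zeta)=g(x,\zeta-b(x,x))$. Substituting $y=x+h$ and translating $z$ gives
\[
\int(Tf)\,g=\scriptM_{\{|x-y|\le1\}}(f_1,f_2).
\]
Let $c_1=1/p$ and $c_2=1-1/q$. If $T$ is bounded, so is $\scriptM_\Omega$ for a small ball $\Omega$. If $\scriptM_\Omega$ is bounded for a large ball $\Omega$, we obtain the estimate for $Tf$ on the unit cube, and we may sum over its translates because $p\le q$. So $T$ is bounded exactly when \eqref{C} holds, that is, when
\[
(s-1)\deg_\nu G\le c_1\deg_\nu H_1+c_2\deg_\nu H_2
\]
for every Lie weight. Replacing $\nu$ on $W$ by the larger weight $\max\{\nu(x,0),\nu(0,y)\}$ preserves \eqref{E:Lie} and the right side. It does not decrease the left side, since $s\ge1$. For weights of this form the condition is the stated one.
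\end{proof}

\section{Deforming a weight into a Lie weight}\label{S:deform}
We first prove the analogue of Proposition \ref{P:bodies} in which norms are replaced by weights.

\begin{definition}\label{D:config}
A \emph{configuration} consists of nonnegative weights $\nu$ on $W$ and $Z$, weights $a_j$ on $K_j$ and $Y_j$, and weights $q_j$ on $W/K_j$ and $Z/Y_j$, such that
\begin{gather}
\label{E:incl}a_j\ge\nu\ \text{ on $K_j$ and on $Y_j$},\qquad q_j(\bar v)\le\nu(v)\ \text{ for $v\in W\cup Z$},\\
\label{E:bracket}q_j\big(\overline{[u,v]}\big)\le a_j(u)+\nu(v)\quad\text{for }u\in K_j,\ v\in W.
\end{gather}
Its \emph{value} is
\[
\Theta:=\sum_jc_j(\deg q_j-\deg a_j)+(s-2)\deg_\nu G,
\]
where each degree is summed over the two layers. Its \emph{excess} is the least $\Gamma\ge0$ such that $\nu([u,v])\le\nu(u)+\nu(v)+\Gamma$ for all $u,v\in W$.
\end{definition}

Each of these inequalities concerns a linear or bilinear map. In adapted bases, it is equivalent to one linear inequality among the values of the weights for each nonzero matrix coefficient of that map.

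\begin{proposition}\label{P:config}
If \eqref{C} holds for every Lie weight, then every configuration has $\Theta\le0$.
\end{proposition}

\begin{lemma}\label{L:deform}
For every configuration of excess $\Gamma>0$, there is a configuration with smaller excess and no smaller value.
\end{lemma}

\begin{proof}[Proof of Proposition \ref{P:config} assuming Lemma \ref{L:deform}]
Suppose that some configuration has $\Theta>0$. After scaling all the weights, $\Theta\ge1$. Fix bases in all the spaces involved. Consider the configurations with $\Theta\ge1$ that are adapted to these bases, each paired with an upper bound $\Gamma\ge0$ for its excess. They form a closed polyhedron, which depends only on which matrix coefficients vanish. There are finitely many such polyhedra, and $\Gamma$ attains its minimum on each nonempty one.

So some configuration has least excess among those with $\Theta\ge1$. By Lemma \ref{L:deform} that excess is $0$, and $\nu$ is a Lie weight. By \eqref{E:incl}, $\deg q_j\le\deg_\nu(G/H_j)$ and $\deg a_j\ge\deg_\nu G-\deg_\nu(G/H_j)$. Hence
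\[
\Theta\le2\sum_jc_j\deg_\nu(G/H_j)-2\deg_\nu G\le0,
\]
a contradiction.
\end{proof}

\begin{proof}[Proof of Lemma \ref{L:deform}]
\textbf{Step 1: the new weight.} Let $(e_i)$ and $(z_k)$ be bases of $W$ and $Z$ adapted to $\nu$. Call $\tau=(\{i,l\},k)$ an \emph{edge} if $[e_i,e_l]$ has a nonzero $z_k$-coefficient, and put
\[
\varepsilon_\tau=\nu(z_k)-\nu(e_i)-\nu(e_l)\le\Gamma.
\]
Call it a \emph{top edge} if $\varepsilon_\tau=\Gamma$. Let $\varphi(\alpha)=-\alpha-\frac12\log(1-2\alpha)$. On $[0,\frac12)$ this function is nonnegative and convex, it tends to infinity at $\frac12$, and $\varphi'(\alpha)=\alpha/(\frac12-\alpha)$. Minimize
\[
\sum_i\varphi(\alpha_i)+\sum_k\beta_k
\]
over $0\le\alpha_i<\frac12$ and $\beta_k\ge0$, subject to
\begin{equation}\label{E:program}
\alpha_i+\alpha_l+\beta_k\ge1\quad\text{for every top edge }(\{i,l\},k).
\end{equation}
The minimum is attained. Since only finitely many sets of top edges can occur, we may also minimize over all adapted bases. Fix minimizing bases and a minimizer $(\alpha,\beta)$. By minimality $\beta_k\le1$, and $\beta_k=0$ unless $k$ belongs to a top edge, in which case $\nu(z_k)\ge\Gamma$.

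Define weights $\nu^t$, adapted to these bases, by
\begin{equation}\label{E:nu t}
\nu^t(e_i)=\nu(e_i)+t\alpha_i,\qquad\nu^t(z_k)=\nu(z_k)-t\beta_k.
\end{equation}
Choose a small $t_0\in(0,\Gamma)$. For $0<t\le t_0$, the weights $\nu^t$ are nonnegative, and every edge satisfies
\begin{equation}\label{E:eps t}
\varepsilon_\tau^t:=\varepsilon_\tau-t(\alpha_i+\alpha_l+\beta_k)\le\Gamma-t.
\end{equation}
So $\nu^t$ has excess at most $\Gamma-t$.

\textbf{Step 2: Lagrange multipliers in any adapted basis.} If $t_0$ is small, the flags of $\nu^t$ do not depend on $t\in(0,t_0]$, and they refine the flags of $\nu$. By (F1), \emph{any} bases adapted to $\nu^{t_0}$ can be indexed so that they are adapted to $\nu^t$ for $0\le t\le t_0$ and satisfy \eqref{E:nu t} with the same $\alpha,\beta$. The excess of $\nu^t$ does not depend on the bases. So \eqref{E:eps t} holds for the edges of the new bases, and \eqref{E:program} holds for their top edges. By the choice made in Step 1, $(\alpha,\beta)$ is therefore also a minimizer of the program for the new bases.

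The constraints are linear, so the Karush--Kuhn--Tucker conditions apply. Put $\gamma_i=\frac12-\alpha_i\in(0,\frac12]$. We obtain numbers $\lambda_\tau\ge0$, indexed by the top edges of the new bases, such that
\begin{gather}
\label{E:KKT1}\alpha_i=\gamma_i\sum_{\tau\ni i}\lambda_\tau,\\
\label{E:KKT2}\sum_{\tau\ni k}\lambda_\tau\le1,\quad\text{with equality if }\beta_k>0,\\
\label{E:KKT3}\beta_k=\gamma_i+\gamma_l\quad\text{if }\tau=(\{i,l\},k)\text{ and }\lambda_\tau>0.
\end{gather}
Here \eqref{E:KKT1} is the equation $\varphi'(\alpha_i)=\sum_{\tau\ni i}\lambda_\tau$. It also holds when $\alpha_i=0$, since then $0=\varphi'(0)\ge\sum_{\tau\ni i}\lambda_\tau$. It follows that
\[
\sum_i\alpha_i=\sum_\tau\lambda_\tau(\gamma_i+\gamma_l)=\sum_k\beta_k,
\]
and hence
\begin{equation}\label{E:volume}
\deg_{\nu^t}G=\deg_\nu G.
\end{equation}

\textbf{Step 3: the new $a_j$ and $q_j$.} Fix $j$ and drop it from the notation. By (F2), choose a basis of $K$ adapted to both $a$ and $\nu^{t_0}$. Likewise choose a basis of $Z/Y$ adapted to both $q$ and the quotient of $\nu^{t_0}$. By (F3), these come from bases $(e_i)$ and $(z_k)$ adapted to $\nu^{t_0}$ in which $K=\langle e_i:i\in I\rangle$ and $Y=\langle z_k:k\in J\rangle$. We apply Step 2 to these bases.

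By \eqref{E:incl}, the numbers
\[
y_i=a(e_i)-\nu(e_i)\quad(i\in I),\qquad y_k'=\nu(z_k)-q(\bar z_k)\quad(k\notin J)
\]
are nonnegative, and
\begin{equation}\label{E:value}
\deg q-\deg a\le\deg_\nu G-2\deg_\nu H-\sum_{i\in I}y_i-\sum_{k\notin J}y_k'.
\end{equation}
Condition \eqref{E:bracket} says that
\begin{equation}\label{E:cover}
y_i+y_k'\ge\varepsilon_\tau\quad\text{for every edge }\tau=(\{i,l\},k)\text{ with }i\in I,\ k\notin J.
\end{equation}
Set
\[
\tilde y_i=\min\{(y_i-t\alpha_i)_+,\Gamma-t\},\qquad\tilde y_k'=\min\{(y_k'-t\beta_k)_+,\Gamma-t\}.
\]
Define $a^t(e_i)=\nu^t(e_i)+\tilde y_i$ for $i\in I$, and $q^t(\bar z_k)=\nu^t(z_k)-\tilde y_k'$ for $k\notin J$. On $Y$ let $a^t=\nu^t$, and on $W/K$ let $q^t$ be the quotient of $\nu^t$. The new weights satisfy \eqref{E:incl}, and they satisfy \eqref{E:value} with equality.

They also satisfy \eqref{E:cover}. If $\tilde y_i$ or $\tilde y'_k$ equals $\Gamma-t$, this follows from \eqref{E:eps t}. Otherwise
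\[
\tilde y_i+\tilde y_k'\ge y_i+y_k'-t\alpha_i-t\beta_k\ge\varepsilon^t_\tau.
\]
Doing this for each $j$ gives a configuration of excess at most $\Gamma-t$.

\textbf{Step 4: the value does not decrease.} Put $\delta_i=(y_i-\tilde y_i)/t$ and $\delta_k'=(y_k'-\tilde y_k')/t$. By \eqref{E:volume} and \eqref{E:value}, it suffices to prove, for each $j$ and all small $t$, that
\begin{equation}\label{E:goal}
\sum_{i\in I}\big(\alpha_i-\tfrac12\delta_i\big)\le\sum_{k\in J}\beta_k+\tfrac12\sum_{k\notin J}\delta_k'.
\end{equation}
For small $t$, we have $\delta_i=0$ if $y_i=0$, $\delta_i=\alpha_i$ if $0<y_i<\Gamma$, and $\delta_i\ge1$ if $y_i\ge\Gamma$. The same statements hold for $\delta_k',y_k',\beta_k$. Let $\theta_i=1,\frac12,0$ in these three cases respectively, and let $\theta_i=0$ for $i\notin I$. Since $\alpha_i<\frac12$, the left side of \eqref{E:goal} is at most
\[
\sum_i\theta_i\alpha_i=\sum_{\tau=(\{i,l\},k)}\lambda_\tau(\theta_i\gamma_i+\theta_l\gamma_l),
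\]
where we used \eqref{E:KKT1}.

Consider a top edge with $\lambda_\tau>0$. If $k\in J$, then $\theta_i\gamma_i+\theta_l\gamma_l\le\beta_k$ by \eqref{E:KKT3}. If $k\notin J$, we claim that $\theta_i\gamma_i+\theta_l\gamma_l\le\frac12\delta_k'$. Because $[K,K]\subset Y$, the indices $i,l$ cannot both lie in $I$. So we may assume that $\theta_l=0$ and $\theta_i\ne0$. By \eqref{E:cover}, $y_i+y_k'\ge\Gamma$, and there are two cases.
\begin{itemize}
\item If $\theta_i=1$, then $y_k'\ge\Gamma$, so $\gamma_i\le\frac12\le\frac12\delta_k'$.
\item If $\theta_i=\frac12$, then $y_k'>0$. Since $\beta_k\le1$, this gives $\gamma_i\le\beta_k\le\delta_k'$.
\end{itemize}
This proves the claim. Summing over the edges and using \eqref{E:KKT2} gives \eqref{E:goal}.
\end{proof}

\section{From weights to convex bodies}\label{S:bodies}
The compactness argument below follows Richardson's proof of the Hilbert--Mumford criterion; see \cite{Birkes}.

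\begin{proof}[Proof of Proposition \ref{P:bodies}]
We first separate the layers. Give $W$ the restriction of $\|\cdot\|_B$, and give $Z\cong G/W$ the quotient norm. In the same way, $A_j$ gives norms on $K_j$ and $Y_j\cong H_j/K_j$, and $Q_j$ gives norms on $W/K_j$ and $Z/Y_j$. The volume of a symmetric convex body is comparable to the product of the volumes of a central section and of the corresponding quotient. So each volume in \eqref{E:bodies} is comparable to the product of the volumes of its two new unit balls.

By compatibility, the maps
\begin{equation}\label{E:maps}
K_j\to W\to W/K_j,\qquad Y_j\to Z\to Z/Y_j,\qquad[\cdot,\cdot]:K_j\times W\to Z/Y_j
\end{equation}
have norm at most $1$. The new norms on $W$ and $Z$ are at least $R^{-1}$ times the Euclidean norm.

By John's theorem and the spectral theorem, each of these $2+4M$ spaces has an orthonormal basis $(e_i)$ and real numbers $v_i$ such that its norm is comparable to $\sum x_ie_i\mapsto\max_i|x_i|e^{v_i}$. Let $\mathbf b$ be the list of these bases and $\mathbf v$ the list of these numbers. Regard $\mathbf v$ as the values of weights adapted to $\mathbf b$. The value $\Theta$ is then a linear function of $\mathbf v$, and
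\[
\log\Big(|B|^{2-s}\prod_j\big(|A_j|/|Q_j|\big)^{c_j}\Big)=\Theta(\mathbf v)+O(1).
\]

Our bounds on the norms give a finite list of inequalities
\begin{equation}\label{E:list}
|t_\iota(\mathbf b)|\,e^{\ell_\iota(\mathbf v)}\le C_R.
\end{equation}
For each matrix coefficient $t_\iota(\mathbf b)$ of a map in \eqref{E:maps}, the form $\ell_\iota(\mathbf v)$ is the number attached to the output vector minus the numbers attached to the input vectors. For each basis vector $e_i$ of $W$ or $Z$, we include one more inequality, with $t_\iota=1$ and $\ell_\iota(\mathbf v)=-v_i$. The functions $t_\iota$ are continuous, and the linear forms $\ell_\iota$ do not depend on $\mathbf b$.

Fix a list of orthonormal bases $\mathbf b_0$. The configurations adapted to $\mathbf b_0$ are exactly the $\mathbf v$ such that $\ell_\iota(\mathbf v)\le0$ whenever $t_\iota(\mathbf b_0)\ne0$. By Proposition \ref{P:config} and Farkas' lemma, $\Theta$ is a nonnegative linear combination of the forms $\ell_\iota$ with $t_\iota(\mathbf b_0)\ne0$. These $|t_\iota|$ are bounded below near $\mathbf b_0$. So \eqref{E:list} bounds $\Theta(\mathbf v)$ from above, uniformly for $\mathbf b$ in a neighborhood of $\mathbf b_0$. The space of all lists $\mathbf b$ is compact, so finitely many such neighborhoods cover it.
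\end{proof}

\section{Algebraic norms and visibility}\label{S:vis}
In this section, implicit constants depend only on the dimension $k$. Both lemmas are trivial when $k=0$. We use that the volumes of a symmetric convex body and its polar have product $\sim1$, which follows from John's theorem.

\begin{definition}
A field of seminorms $N=(N_x)_{x\in\R^k}$ on $\R^k$ has \emph{cost at most $d$} if there is a finite sum such that
\[
N_x(v)\le\sum_ir_i\,|\partial_v\arctan R_i(x)|\quad\text{for all }x,v,\qquad\sum_ir_id_i\le d.
\]
Here $r_i\ge0$, and $R_i$ is a quotient of real polynomials of degree at most $d_i$ whose denominator has no real zeros.
\end{definition}

Costs add under sums of fields. Pulling back by a polynomial map of degree at most $D$ multiplies the cost by at most $D$.

\begin{lemma}\label{L:bezout}
Let $N$ be a continuous field of norms of cost at most $d$, with unit balls $B_x$. Then $\int_{\R^k}|B_x|^{-1}\,dx\lesssim d^k$.
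\end{lemma}

\begin{proof}
Let $\xi_i=r_i\nabla\arctan R_i(x)$. The ball $B_x$ contains the polar of the zonotope $\sum_i[-\xi_i,\xi_i]$. By the formula for the volume of a zonotope,
\[
|B_x|^{-1}\lesssim\sum_{i_1<\dots<i_k}|\det(\xi_{i_1},\dots,\xi_{i_k})|.
\]
The map $(\arctan R_{i_1},\dots,\arctan R_{i_k})$ takes values in a cube of volume $\pi^k$. By B\'ezout's theorem, each value has at most $d_{i_1}\cdots d_{i_k}$ preimages at which the Jacobian is nonzero. By the area formula, the corresponding term has integral at most $\pi^k\prod_lr_{i_l}d_{i_l}$. Summing proves the lemma.
\end{proof}

The next lemma is a version of Guth's visibility theorem \cite{Guth}; a related continuous version is in \cite{G2}. We include a proof because we need the norms in exactly this form. The use of the Borsuk--Ulam theorem is due to Carbery and Valdimarsson \cite{CV}. We use Fourier coefficients where they bisect ellipsoids.

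\begin{lemma}\label{L:vis}
Let $f\ge0$ be continuous and compactly supported on $\R^k$, with $\int f=1$. There is a continuous field of norms of cost $\lesssim1$ whose unit balls satisfy $f(x)|B_x|\le1$ for all $x$.
\end{lemma}

\begin{proof}
The statement is invariant under $f\mapsto r^kf(r\,\cdot)$. Taking $r$ small, we may assume that $f$ is supported in $[-\rho,\rho]^k$ for an integer $\rho\ge1$, and that $\sum_I\sup_If\le2$. Here $I$ runs over the unit lattice cubes in $[-\rho,\rho]^k$. Put $m_I=1+\rho^k\sup_If$, so that $\sum_Im_I\lesssim\rho^k$. For a polynomial $P$, define the norm
\[
N_{I,P}(v)=|v|+\int_I|\partial_v\arctan P|.
\]
Let $B_{I,P}$ be its unit ball and $N^*_{I,P}$ its dual norm.

\textbf{Step 1.} We claim that some $P$ of degree $D\lesssim\rho$ satisfies $|B_{I,P}|\le1/m_I$ for all $I$.

Let $\kappa\ge1$ be a large constant, depending only on $k$, to be chosen below. Since $N^*_{I,P}(\xi)\le|\xi|$, the number of $\xi\in\Z^k$ with $N_{I,P}^*(\xi)<\kappa$ is at most $C\kappa^k/|B_{I,P}|$. Let $n_I=\lceil C\kappa^km_I\rceil$. Choose $D\lesssim\rho$ so that the space of polynomials of degree at most $D$ has dimension greater than $2\sum_In_I$. By Dini's theorem, this space contains a large sphere $S$, centered at $0$, on which $\int_I|\arctan P|\ge1$ for all $I$.

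For $P\in S$ and $\xi\in\Z^k$, put
\[
a_{I,\xi}(P)=\big(m_I|B_{I,P}|-1\big)_+\big(\kappa-N^*_{I,P}(\xi)\big)_+\int_I\arctan P(x)\,e^{-2\pi i\xi\cdot x}\,dx.
\]
These functions of $P$ are continuous and odd. By compactness of $S$, only finitely many of them are not identically zero. For fixed $I$ and $P$, at most $n_I$ of them are nonzero. Choose distinct real numbers $t_\xi$. The Borsuk--Ulam theorem gives $P\in S$ such that
\[
\sum_\xi t_\xi^{\,l}\,a_{I,\xi}(P)=0\qquad\text{for all $I$ and all }0\le l<n_I.
\]
Since Vandermonde matrices are invertible, all $a_{I,\xi}(P)$ vanish.

Suppose that $|B_{I,P}|>1/m_I$ for some $I$. Let $g$ be the periodic extension of $\arctan P|_I$. Then $\hat g(\xi)=0$ whenever $N^*_{I,P}(\xi)<\kappa$. The jumps of $g$ across the faces of $I$ have size at most $\pi$, so
\[
\|g-g(\cdot-v)\|_{L^1(I)}\lesssim N_{I,P}(v).
\]
By John's theorem there is a linear map $T$ with $N_{I,P}(Ty)\le|y|$ and $N^*_{I,P}(\xi)\le\sqrt k\,|T^*\xi|$ for all $y,\xi$. Fix a Schwartz function $\phi$ with $\int\phi=1$ whose Fourier transform is supported in the open unit ball, and put $\epsilon=\sqrt k/\kappa$. The periodic function $\int g(x-\epsilon Ty)\phi(y)\,dy$ has Fourier coefficients $\hat g(\xi)\hat\phi(\epsilon T^*\xi)$, and these all vanish. Hence
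\[
1\le\|g\|_{L^1(I)}\le\int\|g-g(\cdot-\epsilon Ty)\|_{L^1(I)}\,|\phi(y)|\,dy\lesssim\epsilon.
\]
This is false when $\kappa$ is large, which proves the claim.

\textbf{Step 2.} With this $P$, set
\[
N_x(v)=\sum_{i=1}^k\Big|\partial_v\arctan\frac{x_i}\rho\Big|+\frac1\rho\int_{[-1,1]^k}|\partial_v\arctan P(x+h)|\,dh.
\]
For $x\in I$ we have $N_x\ge N_{I,P}/(2\rho)$. Replace the integral by a fine Riemann sum. By uniform continuity, we still have $N_x\ge N_{I,P}/(4\rho)$ for all $I$ and all $x\in I$. The resulting field of norms has cost at most $k+2^kD/\rho\lesssim1$. For $x\in I$, the unit ball of $4N_x$ has volume at most $\rho^k/m_I$, and $f(x)\rho^k/m_I\le1$. So $4N$ is the required field.
\end{proof}

\section{The strong-type inequality}\label{S:strong}
We now prove the sufficiency in Theorem \ref{T:main}(1). Assume \eqref{C} for every Lie weight. Indices with $p_j=\infty$ may be discarded. Fix a continuous, compactly supported $\chi$ with $\mathbf 1_\Omega\le\chi\le1$. After replacing $f_j$ by $|f_j|^{p_j}$ and normalizing, we may assume that $f_j\ge0$ and $\int f_j=1$. We must show that
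\[
\Lambda:=\int_GF\lesssim1,\qquad F:=\chi\prod_j(f_j\circ\pi_j)^{c_j}.
\]
We may assume that $\Lambda>0$, and we put $f=F/\Lambda$.

\subsection{The convex bodies}
Apply Lemma \ref{L:vis} to $f$ on $G$ and to each $f_j$ on $H_j^\perp$, obtaining fields $N^0$ and $N^j$. Using linear coordinates $x_i$ on $G$, define
\[
N_x(v)=N_x^0(v)+\sum_jN^j_{\pi_j(x)}\big(d\pi_j(x)v\big)+\sum_i|\partial_v\arctan x_i|.
\]
This field has cost $\lesssim1$, because each $\pi_j$ has degree at most two.

We pass to the left-invariant frame. Let
\[
J_xv=\frac d{dt}\Big|_{t=0}x\bullet tv=v+\tfrac12[x,v],\qquad\Pi_{j,x}=d\pi_j(x)\circ J_x.
\]
The map $J_x$ has determinant $1$. The map $\Pi_{j,x}$ vanishes on $H_j$. By \eqref{E:pi}, the induced map $G/H_j\to H_j^\perp$ is block triangular, and its diagonal blocks are the natural isometries. So it is a measure-preserving isomorphism. For $u\in H_j$, we have $x\bullet u\bullet tv=x\bullet t(v+[u,v])\bullet u$, and therefore
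\begin{equation}\label{E:rotation}
\Pi_{j,x\bullet u}\,v=\Pi_{j,x}(v+[u,v]).
\end{equation}

Define bodies $B(x)\subset G$, $Q_j(x)\subset G/H_j$ and $A_j(x)\subset H_j$ by
\begin{align*}
\|v\|_{B(x)}&=N_x(J_xv),\\
\|\bar v\|_{Q_j(x)}&=N^j_{\pi_j(x)}(\Pi_{j,x}v),\\
\|u\|_{A_j(x)}&=\|u\|_{B(x)}+\sup\Big\{\dist_{Q_j(x)}\big(\overline{[u,v]},W/K_j\big):v\in W,\ \|\bar v\|_{Q_j(x)}\le1\Big\}.
\end{align*}
The supremum is finite because $[H_j,K_j]\subset Y_j$. These bodies depend continuously on $x$, and they are compatible by construction. For $x$ in the support of $\chi$, the last term of $N_x$ confines $B(x)$ to a Euclidean ball of radius $\lesssim1$. Lemmas \ref{L:bezout} and \ref{L:vis} give
\begin{equation}\label{E:three}
f_j(\pi_j(x))\le|Q_j(x)|^{-1},\qquad f(x)\le|B(x)|^{-1},\qquad\int_G|B(x)|^{-1}\,dx\lesssim1.
\end{equation}

\subsection{The estimate along a fiber}
\begin{lemma}\label{L:fiber}
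Uniformly in $\eta\in H_j^\perp$, we have $\int_{H_j}|A_j(\eta\bullet u)|^{-1}\,du\lesssim1$.
\end{lemma}

\begin{proof}
Fix $j$ and $\eta$, and drop the index $j$. For $u\in H$, the map $J_u$ preserves $H$ and has determinant $1$ there. Define a field of norms $\widetilde N$ on the Euclidean space $H$ by
\[
\widetilde N_u(J_uu')=\|u'\|_{A(\eta\bullet u)},\qquad u'\in H.
\]
Its unit ball at $u$ has volume $|A(\eta\bullet u)|$. By Lemma \ref{L:bezout}, it suffices to show that $\widetilde N$ has cost $\lesssim1$. The term $\|u'\|_{B(\eta\bullet u)}$ contributes the pullback of $N$ by the affine map $u\mapsto\eta\bullet u$, which has cost $\lesssim1$. It remains to treat the supremum.

All points of the fiber have the same image $\eta$. So at all of them, $\|\cdot\|_Q$ is defined from the single norm $N^j_\eta$ on $H^\perp$. By John's theorem, choose an inner product on $H^\perp$ whose norm $\|\cdot\|$ is comparable to $N^j_\eta$. Let $E(u)$ be the orthogonal projection, for this inner product, onto $\Pi_{\eta\bullet u}(W)$.

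By \eqref{E:rotation}, this subspace has the basis $\Pi_\eta(v_i+[u,v_i])$, where $(v_i)$ is a basis of $W\cap K^\perp$. In an orthonormal basis for $\|\cdot\|$, we can therefore write $E=\Phi(\Phi^T\Phi)^{-1}\Phi^T$, where $\Phi(u)$ is a matrix of full column rank that is affine in $u$. Hence the entries $E_{ab}$ are quotients of polynomials of degree at most $2\dim W$, with positive denominator. They also satisfy $|E_{ab}|\le1$.

Let $x=\eta\bullet u$, $u'\in H$ and $v\in W$. By \eqref{E:rotation},
\[
\big(1-E(u\bullet tu')\big)\,\Pi_x(v+t[u',v])=0\qquad\text{for all }t.
\]
Differentiating at $t=0$ gives
\[
(1-E(u))\,\Pi_x[u',v]=(\partial_{J_uu'}E)(u)\,\Pi_xv.
\]
The norm of the left side is comparable to $\dist_{Q(x)}(\overline{[u',v]},W/K)$, and $\|\Pi_xv\|\sim\|\bar v\|_{Q(x)}$. Since $|E_{ab}|\le1$, the supremum in $\|u'\|_{A(x)}$ is at most
\[
C\sum_{a,b}|\partial_{J_uu'}\arctan E_{ab}(u)|.
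\]
This field has cost $\lesssim1$, with a constant that does not depend on $N^j_\eta$.
\end{proof}

\subsection{Conclusion of the proof}
Put
\[
g=|B|^{-1},\qquad g_j=(f_j\circ\pi_j)\,|A_j|^{-1}.
\]
By \eqref{E:three}, we have $f\le g$ and $\int_Gg\lesssim1$. By \eqref{E:fubini} and Lemma \ref{L:fiber}, we have $\int_Gg_j\lesssim\int f_j=1$. On the support of $\chi$, \eqref{E:three} and Proposition \ref{P:bodies} give
\begin{equation}\label{E:pointwise}
F^2\le\prod_j\Big(\frac{f_j\circ\pi_j}{|Q_j|}\Big)^{c_j}\lesssim g^{2-s}\prod_jg_j^{c_j}.
\end{equation}

If $s\le2$, take square roots. H\"older's inequality gives
\[
\Lambda\lesssim\int_Gg^{1-s/2}\prod_jg_j^{c_j/2}\lesssim1.
\]
If $s>2$, then $g^{2-s}\le f^{2-s}$ wherever $f>0$. Since $F=\Lambda f$, \eqref{E:pointwise} becomes $\Lambda^2f^s\lesssim\prod_jg_j^{c_j}$. Taking $s$-th roots and applying H\"older's inequality gives
\[
\Lambda^{2/s}=\Lambda^{2/s}\int_Gf\lesssim\int_G\prod_jg_j^{c_j/s}\lesssim1.
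\]
In both cases $\Lambda\lesssim1$. Together with Lemmas \ref{L:nec} and \ref{L:scaling}, this proves Theorem \ref{T:main}.\qed

\end{document}
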